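\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{letcor}[letthm]{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Prop]{Example}
\newcommand{\PK}{\mathbb{P}^1_K}
\newcommand{\PB}{\mathsf{P}^1_K}
\newcommand{\HK}{\mathbb{H}_K}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\RFix}{RFix}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ram}{Ram}

\begin{document}

\title[Rigidity and equidistribution for repelling cycles]{Rigidity and equidistribution for repelling cycles in non-Archimedean dynamics}
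\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-Archimedean rational map with no classical repelling cycle has uniformly Lipschitz iterates. This proves Hsia's repelling density conjecture over every field of characteristic zero. In positive characteristic the conjecture can fail, and it fails exactly for the maps having one or two classical repelling periodic points. We then prove the conjecture of Favre and Rivera-Letelier that repelling periodic points, weighted by local degree, equidistribute towards the equilibrium measure. The classical ones carry a proportion $0$, $1/2$ or $1$ of the limit, which we determine for every map. No assumption is made on the ramification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Rigidity}
Fatou and Julia proved that the repelling cycles of a complex rational map are dense in its Julia set. The non-Archimedean analogue for classical points is the \emph{repelling density conjecture}, which goes back to Hsia \cite{Hsia}; see \cite[Conjecture~17.1]{survey}. B\'ezivin \cite{Bez} showed that in characteristic zero a single classical repelling cycle suffices, so the problem is to produce one. This has been done for maps with positive Lyapunov exponent \cite{Oku}, for cubic polynomials \cite{BH}, and for $p$-adic rational maps of degree two \cite{DJR} and three \cite{Tru}. Favre and Rivera-Letelier did it for tame maps \cite[Corollaire~D]{FRL}. Most recently, Fan, Nie and Wang \cite{FNW} treated the maps over $\mathbb{C}_p$ whose classical Julia set contains a nonempty compact invariant set, which covers coefficients in $\overline{\mathbb{Q}}_p$.

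Throughout, $K$ is an algebraically closed field of any characteristic, complete for a nontrivial non-Archimedean absolute value, and $R\in K(T)$ has degree $d\ge2$. We write $\PB$ for the Berkovich projective line, $\PK$ for its classical points, and $\HK=\PB\setminus\PK$. Let $J_R\subseteq\PB$ be the Julia set, $\Rep(R)$ the set of repelling periodic points in $\PK$, $\|R'\|$ the spherical derivative, and $\diam$ the projective diameter. By submultiplicativity, the limit
\[
\chi_{\max}(R)=\lim_{n\to\infty}\frac1n\log\max_{\PB}\|(R^n)'\|
\]
exists in $[-\infty,+\infty)$.

\begin{letthm}\label{t:A}
The following properties are equivalent.
\begin{enumerate}
\item $\Rep(R)$ is empty.
\item $J_R$ is contained in $\HK$.
\item There is $r>0$ such that $\diam\ge r$ on $J_R$.
\item The iterates of $R$ are uniformly Lipschitz for the chordal metric of $\PK$.
\item $\chi_{\max}(R)\le0$.
\end{enumerate}
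\end{letthm}

In \cite[Th\'eor\`eme~B(2)]{FRL}, property (3) is obtained when the Lyapunov exponent vanishes and the equilibrium measure lives on $\HK$. Theorem~\ref{t:A} gives it under a condition that is plainly necessary.

\begin{letcor}\label{c:B}
The set $\Rep(R)$ is dense in $J_R\cap\PK$, unless $K$ has positive characteristic and $\Rep(R)$ has exactly one or two elements. In particular, the repelling density conjecture holds for every rational map in characteristic zero.
\end{letcor}

Both exceptions occur in every positive characteristic, and density then fails (Example~\ref{ex:p}).

The starting point of the proof is the inequality $\|R'\|\le\diam\circ R/\diam$ of \cite{FRL}, which bounds $\log\|R'\|$ by the coboundary of $\log\diam$. When $\Rep(R)$ is empty, we replace $\log\diam$ by the potential of a positive measure \emph{of mass two}. Such a potential has only finitely many strong poles. Hence small balls grow very little while they are mapped injectively, and this growth is cancelled at the next ramified step. The potential is a sub-action in the sense of ergodic optimization \cite{Jen}. The subharmonicity behind its construction is akin to that used by Makarov and Smirnov \cite{MS} for complex maps; a related comparison of the derivatives along a fibre appears in \cite[\S2]{FNW}.

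\subsection*{Equidistribution and the Lyapunov exponent}
Let $\rho_R$ be the equilibrium measure and $\chi(R)=\int\log\|R'\|\dd\rho_R$ its Lyapunov exponent. A fixed point in $\HK$ is \emph{repelling} if the local degree there is at least two. Let $\RFix(R^n)$ be the set of all repelling fixed points of $R^n$ in $\PB$. Our second theorem is Conjecture~1 of \cite{FRL}.

\begin{letthm}\label{t:C}
As $n\to\infty$, we have the weak convergence
\[
\frac1{d^n}\sum_{x\in\RFix(R^n)}\deg_{R^n}(x)\,\delta_x\longrightarrow\rho_R .
\]
\end{letthm}

Favre and Rivera-Letelier proved this for affine Bernoulli maps. Bottiglione \cite{Bot} proved it for polynomials, for maps with $\chi(R)>0$, and conditionally for maps with connected Julia set.

By \cite[Th\'eor\`eme~B(3)]{FRL}, the classical repelling points alone equidistribute when $\chi(R)>0$. We find their distribution for every $R$.

\begin{letthm}\label{t:D}
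As $n\to\infty$, we have the weak convergence
\[
\frac1{d^n}\sum_{x\in\RFix(R^n)\cap\PK}\delta_x\longrightarrow\theta(R)\,\rho_R,
\]
where
\[
\theta(R)=\begin{cases}1&\text{if }\chi(R)>0,\\ 1/2&\text{if }\chi(R)=0\text{ and }\#\Rep(R)\ge3,\\ 0&\text{otherwise.}\end{cases}
\]
\end{letthm}

In characteristic zero, Corollary~\ref{c:B} and \cite[Th\'eor\`eme~B(2)]{FRL} show that $\theta(R)=1/2$ if and only if $\chi(R)=0$ and $\rho_R(\PK)=1$. This is precisely the case left out by the three parts of that theorem. It occurs for an open set of parameters in Example~\ref{ex:half}.

The rigidity theorem \cite[Th\'eor\`eme~A]{FRL} reduces Theorems~\ref{t:C} and~\ref{t:D} to the case where $\rho_R$ charges no segment. We then place almost all periodic points in balls on which an iterate behaves like a polynomial, and count there. The value $1/2$ comes from the central limit theorem.

\subsection*{Plan}
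Section~\ref{s:1} collects background. Theorem~\ref{t:A} and Corollary~\ref{c:B} are proved in \S\ref{s:2}, Theorem~\ref{t:C} in \S\ref{s:3}, and Theorem~\ref{t:D} in \S\ref{s:4}. Section~\ref{s:5} gives examples and discusses Conjecture~2 of \cite{FRL}, which we do not settle.

\section{Conventions, notation, background}\label{s:1}

Standard facts quoted without a reference can be found in \cite{BR,Ben,FRL10,Jon}. We abbreviate $J=J_R$ and $\rho=\rho_R$.

\subsection{The Berkovich line}
Let $o$ be the Gauss point, and let $\la x,y\ra\in[0,+\infty]$ be the hyperbolic length of $[o,x]\cap[o,y]$. Thus $\diam(x)=e^{-\la x,x\ra}$, and the chordal distance of $z,w\in\PK$ is $e^{-\la z,w\ra}$.

A \emph{ball} is a connected component of the complement of a point of type II or III; in particular it is open. The balls not containing $o$ are the sets
\[
B(z,r)=\{x\in\PB:\la x,z\ra>\log(1/r)\},\qquad z\in\PK,\ 0<r\le1 .
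\]
Two of these are nested or disjoint. We write $\zeta(z,r)$ for the boundary point of $B(z,r)$. A \emph{finite tree} is the convex hull of a nonempty finite set. If it contains $o$, the components of its complement are balls. A ball that meets a finite tree contains one of its ends.

For a signed Radon measure $\mu$ and $x\in\HK$, put
\[
V_\mu(x)=-\int\la x,y\ra\dd\mu(y),\qquad\text{so that}\quad\Delta V_\mu=\mu-\mu(\PB)\delta_o .
\]
The integrand is continuous in $y$, so $V_\mu(x)$ is weakly continuous in $\mu$. If $\mu$ has finite support, the formula extends $V_\mu$ to the classical points outside the support. Let $\cS$ be the set of functions $c+V_\mu$ with $c\in\mathbb{R}$ and $\mu$ positive of mass $2$. These are the $2\delta_o$-subharmonic functions. The set $\cS$ contains the constants and is stable under finite maxima \cite[\S2.5]{Jon}.

\subsection{Rational maps}
We use the following facts.
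\begin{enumerate}
\item[(F1)] The image of a finite tree is a finite tree. If $C$ is a ball and $o\notin C\cup R(C)$, then $R(C)$ is a ball with boundary $R(\partial C)$, and $R|_C$ is a power series in suitable coordinates. In that case, for every ball $B\subseteq R(C)$, the components of $C\cap R^{-1}(B)$ are balls.
\item[(F2)] The measure $\rho$ is invariant and mixing, has support $J$, has no atom in $\PK$, and satisfies $R^*\rho=d\rho$. If $B$ is a ball and $W$ a component of $R^{-n}(B)$, then $R^n\colon W\to B$ is onto, has a degree $\deg_{R^n}(W)$, and $\rho(W)=d^{-n}\deg_{R^n}(W)\rho(B)$.
\item[(F3)] If an open set $U$ meets $J$, then $\bigcup_nR^n(U)\supseteq\HK$, and $R^n(U)\supseteq J$ for large $n$. Classical points of $J$ have infinite backward orbits. Repelling periodic points lie in $J$ and are of type I or II.
\item[(F4)] The function $\|R'\|=|R'|\max\{1,|T|\}^2/\max\{1,|R|\}^2$ extends continuously to $\PB$ and obeys the chain rule. We have $\|R'\|\diam\le\diam\circ R$. If $R$ is separable, with ramification divisor $\Ram$ of degree $2d-2$, then $\phi=\log\|R'\|$ satisfies
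\[
\Delta\phi=\Ram+2\delta_o-2R^*\delta_o .
\]
See \cite[Proposition~3.1, Corollaire~3.5]{FRL}.
\item[(F5)] If $\rho$ charges a segment of $\HK$, possibly a single point, there are two cases. Either $R$ has potential good reduction, and $J$ is one fixed point of local degree $d$; or $R$ is affine Bernoulli \cite[Th\'eor\`eme~A]{FRL}. In the second case $J\subset\HK$ and the conclusion of Theorem~\ref{t:C} holds \cite[Proposition~1.3(2),(5)]{FRL}.
\end{enumerate}

\subsection{Small balls}
Fix $L>1$ such that $\diam>1/L$ on $R^{-1}(o)$.

\begin{Lem}\label{l:local}
We have $\|R'\|\le L$, and the following properties hold.
\begin{enumerate}
\item If $z\in\PK$ and $r\le1/L$, then $R(\zeta(z,r))=\zeta(R(z),r')$ and $R(B(z,r))=B(R(z),r')$ for some $r'\le Lr$.
\item If $x$ is of type II or III, then $\diam R(x)\le L\diam(x)$ and
\[
\diam R(x)\le\max\{\|R'\|(x)\diam(x),\ L^2\diam(x)^2\}.
\]
\item If $0<r\le L^{-2}\|R'\|(z)$, then $\|R'\|$ is constant on $B(z,r)$, and $R$ maps this ball isomorphically onto $B(R(z),\|R'\|(z)r)$, multiplying chordal distances by $\|R'\|(z)$.
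\end{enumerate}
\end{Lem}

\begin{proof}
Using $\mathrm{PGL}(2,\mathcal{O}_K)$ in the source and in the target, assume $z=R(z)=0$. The image of $B(0,1/L)$ omits $o$, so it lies in $B(0,1)$. Hence $R=\sum_{k\ge1}a_kT^k$ there, with $|a_k|\le L^k$ and $|a_1|=\|R'\|(z)$. This gives $\|R'\|\le L$ and (1), with $r'=\max_k|a_k|r^k$. For $r<1/L$ we have $\|R'\|(\zeta(0,r))\ge|a_1|$, and $|a_k|r^k\le L^2r^2$ for $k\ge2$. This proves (2), which is trivial when $\diam(x)\ge1/L$. In (3), the linear term strictly dominates all others on $B(0,r)$.
\end{proof}

\section{Maps without a classical repelling cycle}\label{s:2}

This section proves Theorem~\ref{t:A} and Corollary~\ref{c:B}. We first show that a positive maximal exponent forces a repelling cycle (\S\ref{ss:max}). When the maximal exponent is not positive, we bound $\phi$ by the coboundary of a potential (\S\ref{ss:cob}), and use this to control the growth of balls (\S\ref{ss:A}).

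\subsection{The maximal exponent}\label{ss:max}
The next statement follows from a closing argument of Pesin type, as in \cite{BD} and \cite[\S3.8]{FRL}.

\begin{Prop}\label{p:close}
If $\chi_{\max}(R)>0$, then $\Rep(R)\ne\emptyset$.
\end{Prop}

\begin{proof}
The function $\phi$ is upper semicontinuous. Let $x_n$ maximize $\|(R^n)'\|$. Any cluster point of $\frac1n\sum_{j<n}\delta_{R^j(x_n)}$ is an invariant Radon probability measure for which the integral of $\phi$ is at least $\chi_{\max}(R)$. By Bauer's maximum principle there is an ergodic one, $\nu$, with $\chi=\int\phi\dd\nu>0$. In particular $\phi\in L^1(\nu)$.

By (F4), $\|(R^n)'\|(x)\le1/\diam(x)$ on $\HK$, so Birkhoff's theorem gives $\nu(\HK)=0$. By inner regularity, $\nu$ is carried by an invariant $\sigma$-compact subset of the metric space $\PK$. Consider its natural extension, whose points are backward orbits $(z_{-k})_{k\ge0}$, and put $\ell_k=\|(R^k)'\|(z_{-k})$. Almost surely $\frac1k\log\ell_k\to\chi$. Hence $\frac1k\phi(z_{-k})\to0$, and
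\[
s=\inf_{k\ge1}L^{-2}\|R'\|(z_{-k})\,\ell_k>0 .
\]
For $r\le\min\{s,1\}$, Lemma~\ref{l:local}(3) shows that $R^k$ maps $B(z_{-k},r/\ell_k)$ onto $B(z_0,r)$, multiplying distances by $\ell_k$.

Choose $r\le1$ and a ball $B=B(z,r)$ such that the event $\{s\ge r,\ z_0\in B\}$ has positive measure. By Poincar\'e recurrence, it contains a backward orbit with $z_{-k}\in B$ and $\ell_k>1$ for some $k$. The corresponding inverse branch of $R^k$ is a contraction of the complete metric space $B\cap\PK$. Its fixed point belongs to $\Rep(R)$.
\end{proof}

\subsection{A subharmonic coboundary}\label{ss:cob}
The following is the main step.

\begin{Prop}\label{p:cob}
If $\chi_{\max}(R)\le0$, there is a positive Radon measure $\mu$ of mass $2$ such that $\phi\le V_\mu\circ R-V_\mu$ on $\HK$. Consequently,
\begin{equation}\label{e:cob}
\log\|(R^n)'\|\le-V_\mu\quad\text{on }\HK,\text{ for all }n\ge0 .
\end{equation}
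\end{Prop}

The proof uses one lemma.

\begin{Lem}\label{l:sub}
For every separable nonconstant rational map $f$, the function $u(y)=\max_{f(x)=y}\log\|f'\|(x)$ on $\HK$ belongs to $\cS$.
\end{Lem}

\begin{proof}
Let $\gamma$ be either $f'$ or $T^2f'$. Its poles on the projective line lie in $f^{-1}(\infty)$, so it is integral over $K[f]$. Its characteristic polynomial over $K(f)$ is therefore $X^D+\sum_{k=1}^Da_{k,\gamma}(f)X^{D-k}$, where $D=\deg f$ and the $a_{k,\gamma}$ are polynomials. The formula for the largest root of a monic polynomial gives $\max_{f(x)=y}|\gamma(x)|=\max_k|a_{k,\gamma}(y)|^{1/k}$. Since $\max\{|f'|,|T^2f'|\}=\|f'\|\max\{1,|f|\}^2$, we obtain
\[
u=\max_{k,\gamma}\Big(\frac1k\log|a_{k,\gamma}|-2\log\max\{1,|T|\}\Big),
\]
where we omit the zero polynomials. As $u$ is bounded above, $\deg a_{k,\gamma}\le2k$. Up to a constant, each term is thus the potential of a positive measure of mass $2$: it puts mass $1/k$ on each root of $a_{k,\gamma}$, counted with multiplicity, and the remaining mass at $\infty$. So $u\in\cS$.
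\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cob}]
If $R$ is inseparable, then $\phi=-\infty$ and any $\mu$ works. Otherwise let $u_n\in\cS$ be given by Lemma~\ref{l:sub} for $f=R^n$; thus $u_0=0$. By the chain rule, $u_{n+1}\circ R\ge u_n+\phi$.

Fix $\e>0$. Since $\chi_{\max}(R)\le0$, we have $u_n-n\e\le u_0$ for all large $n$. So $U_\e=\sup_{n\ge0}(u_n-n\e)$ is a finite maximum, and $U_\e=c_\e+V_{\mu_\e}$ with $\mu_\e$ positive of mass $2$. We have $U_\e\circ R\ge U_\e+\phi-\e$. The constant $c_\e$ cancels, leaving
\[
\phi-\e\le V_{\mu_\e}\circ R-V_{\mu_\e}.
\]
Any weak cluster point $\mu$ of $\mu_\e$ as $\e\to0$ satisfies the required inequality. Summing it along an orbit and using $V_\mu\le0$ gives \eqref{e:cob}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:A}}\label{ss:A}
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) and (4)$\Rightarrow$(1) are clear, and (1)$\Rightarrow$(5) is Proposition~\ref{p:close}. Assume (5); we prove (3) and (4). Note that no classical cycle is repelling. Let $\mu$ be given by Proposition~\ref{p:cob}, and consider the finite set
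\[
E=\{z\in\PK:\mu(\{z\})\ge1/4\}.
\]

\begin{Lem}\label{l:quarter}
For every open set $U\supseteq E$ there is $C>0$ such that $\|(R^n)'\|\le C\diam^{-1/4}$ on $\HK\setminus U$ for all $n\ge0$.
\end{Lem}

\begin{proof}
Call a ball $B(z,e^{-t})$ \emph{heavy} if it has mass at least $1/4$ and is not contained in $U$. For each $t$ there are at most eight heavy balls, and enlarging the radius of a heavy ball keeps it heavy. Suppose there are heavy balls for arbitrarily large $t$. K\"onig's lemma then gives a nested sequence of them with radii tending to $0$. As $K$ is complete, they shrink to a classical point, which lies in $E$. They are thus eventually contained in $U$, a contradiction. So there is $t_0$ such that no ball is heavy for $t\ge t_0$.

Let $x\in\HK\setminus U$. For $0\le t<\la x,x\ra$, the set $\{y:\la x,y\ra>t\}$ is a ball of radius $e^{-t}$ containing $x$. Therefore
\[
-V_\mu(x)=\int_0^{\la x,x\ra}\mu\{y:\la x,y\ra>t\}\dd t\le2t_0+\tfrac14\la x,x\ra ,
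\]
and we conclude by \eqref{e:cob}.
\end{proof}

For $x$ of type II or III, put $r_n=\diam R^n(x)$. Let $\tau(x)$ be the least $n\ge0$ such that $r_{n+1}>\|R'\|(R^n(x))\,r_n$, with $\tau(x)=\infty$ if there is none. Thus
\begin{equation}\label{e:free}
r_n\le\|(R^{n-j})'\|(R^j(x))\,r_j\qquad\text{for }0\le j\le n\le\tau(x).
\end{equation}

\begin{Lem}\label{l:holder}
There is $C\ge1$, independent of $x$, such that $r_n\le Cr_0^{3/4}$ for all $n\le\tau(x)$.
\end{Lem}

\begin{proof}
By \eqref{e:free} and Lemma~\ref{l:quarter}, the estimate holds outside any given open neighborhood of $E$. It remains to prove it for $x$ near each $z\in E$.

Suppose $z$ is preperiodic, and let $w=R^j(z)$ have period $q$. As $w$ is not repelling, a small ball around $w$ is mapped into itself by $R^q$, and $\|(R^q)'\|\le1$ on it. Hence $\|(R^n)'\|\le L^{j+q}$ for all $n$ on a fixed neighborhood of $z$, and \eqref{e:free} applies.

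Otherwise $R^j(z)\notin E$ for some $j$. Choose disjoint open sets $U\supseteq E$ and $U'\ni R^j(z)$, and let $x\in R^{-j}(U')$. For $n\le j$ we have $r_n\le L^jr_0$. For $j\le n\le\tau(x)$, \eqref{e:free} and Lemma~\ref{l:quarter} give $r_n\le Cr_j^{3/4}\le C(L^jr_0)^{3/4}$.
\end{proof}

Now choose $r>0$ so small that $Cr^{3/4}<1/L$ and $L^2C^2r^{3/2}\le r$. Suppose $r_0\le r$. Then $r_n<1/L$ for $n\le\tau=\tau(x)$. If $\tau$ is finite, Lemma~\ref{l:local}(2) gives
\[
r_{\tau+1}\le L^2r_\tau^2\le L^2C^2r^{3/2}\le r ,
\]
and we may start again from $R^{\tau+1}(x)$. Hence $r_n<1/L$ for every $n$.

Take $x=\zeta(z,r)$, with $z\in\PK$ arbitrary. By Lemma~\ref{l:local}(1), $R^n(B(z,r))=B(R^n(z),r_n)$ for all $n$. These balls omit $o$, so $B(z,r)$ is disjoint from $J$ by (F3). Every point of diameter less than $r$ lies in such a ball, which proves (3). By the Schwarz lemma, $R^n$ is $r^{-1}$-Lipschitz on $B(z,r)\cap\PK$. The same bound is trivial for points at distance at least $r$, which proves (4). \qed

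\subsection{Proof of Corollary~\ref{c:B}}
By Theorem~\ref{t:A} we may assume $\Rep(R)\neq\emptyset$; then $R$ is separable. For $z_0\in\Rep(R)$, let $Z(z_0)$ be the set of $a\in\PK$ such that, for some $m\ge0$, $R^m(a)=z_0$ and the integer $\deg_{R^m}(a)$ is nonzero in $K$. This set is forward invariant. In characteristic zero it is infinite, by (F3).

\smallskip
\emph{Suppose some $Z=Z(z_0)$ is infinite.} We use Julia's homoclinic argument, as in \cite{Bez}. A critical orbit that meets $Z$ is finite. So we can choose $a_0\in Z$ outside all critical orbits and outside the cycle of $z_0$. All iterated preimages of $a_0$ then lie in $Z$. Assume $z_0=0$, and let $q$ be its period and $\lambda$ its multiplier. On a small ball $B_0$ around $0$, the map $R^q$ has an inverse branch $g$ that fixes $0$ and divides distances by $|\lambda|$.

Let $U$ be a ball meeting $J$. By (F3), $U$ contains an iterated preimage $a$ of $a_0$, and $B_0$ contains an iterated preimage $b\neq0$ of $a$. Take an iterate $F$ of $R$ with $F(b)=0$ and $k=\deg_F(b)$ nonzero in $K$. There is $c>0$ such that, on a small closed disk around $b$,
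\[
|F(z)|=c|z-b|^k,\qquad|F'(z)|=|k|c|z-b|^{k-1},\qquad|g^n(z)|=|b||\lambda|^{-n}.
\]
For large $n$, Rouch\'e's theorem gives $z_n$ in this disk with $F(z_n)=g^n(z_n)$. Then $c|z_n-b|^k=|b||\lambda|^{-n}$, so $z_n\to b$. The point $z_n$ is fixed by $R^{qn}\circ F$, with multiplier of absolute value
\[
|\lambda|^n|F'(z_n)|=|k||b|/|z_n-b|\longrightarrow\infty .
\]
For large $n$ its cycle is repelling and meets $U$. This proves density.

\smallskip
\emph{Suppose every $Z(z_0)$ is finite.} Then $K$ has characteristic $p>0$. Let $\Sigma$ be a finite union of these sets. At a point $x\in R^{-1}(\Sigma)\setminus\Sigma$, the local degree is divisible by $p$, so $\Ram$ has multiplicity at least $\deg_R(x)$. At $x\in\Sigma$ it has multiplicity at least $\deg_R(x)-1$. Hence $2d-2\ge d\,\#\Sigma-\#\Sigma$, that is, $\#\Sigma\le2$. It follows that $\#\Rep(R)\le2$. \qed

\section{Returning balls}\label{s:3}

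We now prove Theorem~\ref{t:C}. A ball $W$ is \emph{returning} for a rational map $f$ if $f(W)$ is a ball containing $\overline W$. We write $\deg_f(W)$ for the degree of $f\colon W\to f(W)$. We count repelling points inside and outside a family of returning balls (\S\ref{ss:count}), and then construct a family of almost full degree for $R^n$ (\S\ref{ss:construct}).

\subsection{Counting repelling points}\label{ss:count}
The first lemma is a local form of Rivera-Letelier's mass formula for polynomials; see \cite[\S4]{FP} and \cite{Bot}.

\begin{Lem}\label{l:in}
A returning ball $W$ contains exactly $\deg_f(W)$ classical fixed points, counted with multiplicity, and
\[
\sum_{x\in\RFix(f)\cap W}\deg_f(x)=\deg_f(W).
\]
\end{Lem}

\begin{proof}
In a suitable coordinate, $W=\{|T|<r\}$ and $f(W)=\{|T|<r'\}$ with $r<r'$. The first assertion is Rouch\'e's theorem. To each classical fixed point $z\in W$ we attach a point $x(z)\in\RFix(f)$. If $z$ is repelling, it is a simple fixed point, and we put $x(z)=z$.

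Otherwise write $f=z+\sum_{k\ge1}a_k(T-z)^k$ and $\psi_z(t)=\max_k|a_k|t^{k-1}$. This continuous nondecreasing function is at most $1$ for small $t$, and tends to $r'/r>1$ as $t\to r$. Let $t$ be the largest radius with $\psi_z(t)=1$, and let $x(z)$ be the point associated with the disk $D=\{|T-z|\le t\}$. The largest $k$ with $|a_k|t^{k-1}=1$ is at least $2$. So $x(z)$ is fixed, of local degree $k$, and $f-T$ has exactly $k$ zeros in $D$. If $z'$ is one of them, then $\psi_{z'}=\psi_z$ on $[t,r)$, so $x(z')=x(z)$.

Conversely, a repelling fixed point in $W\cap\HK$ is of type II, and its disk is mapped onto itself with degree at least $2$. That disk contains a fixed point $z$, and the given point is $x(z)$. Thus $z\mapsto x(z)$ is onto, and its fibre over $x$ has $\deg_f(x)$ elements, counted with multiplicity.
\end{proof}

The second lemma can also be extracted from Bottiglione's counting formula \cite[Theorem~A]{Bot}, a relative of Rumely's weight formula \cite{Rum}. We include a short proof. Like Bottiglione's, it counts the preimages of a point that lie beyond that point.

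\begin{Lem}\label{l:out}
Let $\cW$ be a finite family of pairwise disjoint returning balls for $f$, with union $\Omega$. Then
\[
\sum_{x\in\RFix(f)\setminus\Omega}\deg_f(x)\le2\Big(\deg f-\sum_{W\in\cW}\deg_f(W)\Big).
\]
\end{Lem}

\begin{proof}
For a ball $B$, put $m(B)=(f^*\delta_{\partial B})(B)$. If $W$ is returning, then $m(W)=\deg_f(W)$. Put $w(x)=\deg_f(x)-1$ if $f(x)=x$, and $w(x)=0$ otherwise. Let $x\in B$ be of type II or III, and let $B_1,\dots,B_s$ be distinct components of $\PB\setminus\{x\}$ not containing $\partial B$. We claim that
\begin{equation}\label{e:super}
w(x)+\sum_{j}m(B_j)\le m(B).
\end{equation}

Write $x(t)$ for the point associated with $\{|T|\le t\}$. Choose the coordinate so that $B=\{|T|<r\}$ and $x=x(r')$ with $r'<r$. Let $m'$ be the mass of $f^*\delta_x$ on $\{|T|\le r'\}$. Write $f=P/Q$ in lowest terms, with $P=\sum p_jT^j$ and $TQ=\sum q_jT^j$. On the affine line we have $f^*\delta_{x(t)}=\Delta\log\max\{|P|,t|Q|\}$. Taking slopes along $[0,\infty]$, we see that $m(B)$ is the smallest $j$ maximizing
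\[
\max\{|p_j|t^j,\ |q_{j+1}|t^{j+1}\}
\]
for $t=r$, and that $m'$ is the largest $j$ maximizing it for $t=r'$.

Put $c_j=\max\{|p_j|,|q_j|\}$. Let $i$ be the smallest index maximizing $c_jr^j$, and $i'$ the largest maximizing $c_jr'^{\,j}$. Then
\[
m'\le i'\le i\le m(B)+1 .
\]
If $m'=m(B)+1$, then $i=i'$ and $|p_i|=|q_i|=c_i$. In that case the terms of index $i$ strictly dominate in $P$ and in $TQ$ on $r'<|T|<r$. So $f$ fixes $x(t)$ for $r'<t<r$, and it fixes $x$ by continuity. Thus $m'\le m(B)$ if $x$ is not fixed, and $m'\le m(B)+1$ in any case. Since $m'\ge\sum_jm(B_j)+(f^*\delta_x)(\{x\})$, this proves \eqref{e:super}.

Let $X$ be a finite subset of $\RFix(f)\setminus\Omega$. Add to $\cW$ a small returning ball of degree one around each point of $X\cap\PK$, keeping the balls disjoint from each other and from $X\cap\HK$. Consider the convex hull of $X\cap\HK$ and of the boundary points of all these balls. It avoids the balls. Take as its vertices these points and its branch points, and choose one vertex $v_0$ as a root.

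For a vertex $v\ne v_0$, let $B_v$ be the ball containing $v$ whose boundary is the parent of $v$. Apply \eqref{e:super} to $v\in B_v$, taking as $B_j$ the balls $B_{v'}$ of the children $v'$ of $v$ and the returning balls with boundary $v$. At the root, the corresponding left side is at most $(f^*\delta_{v_0})(\PB)=\deg f$. Adding these inequalities gives
\[
\sum_{W\in\cW}\deg_f(W)+\#(X\cap\PK)+\sum_{x\in X\cap\HK}(\deg_f(x)-1)\le\deg f,
\]
where $\cW$ is the original family. Finally, $\deg_f(x)\le2(\deg_f(x)-1)$ on $X\cap\HK$.
\end{proof}

\subsection{Construction of returning balls}\label{ss:construct}
We adapt the inverse branch construction of \cite{FLM,Lyu}, in the form given to it in \cite[Lemme~3.15]{FRL}. The branches are allowed to ramify.

\begin{Prop}\label{p:return}
Suppose $\rho$ charges no segment of $\HK$. Let $\e>0$ and let $\Gamma_*$ be a finite tree. There are pairwise disjoint balls $B_1,\dots,B_k$ of positive measure, disjoint from $\Gamma_*$, with $\sum_i\rho(B_i)\ge1-\e$, and with the following property. For each $i$ and all large $n$, there is a family $\cW_{i,n}$ of components of $R^{-n}(B_i)$ such that:
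\begin{enumerate}
\item each $W\in\cW_{i,n}$ is a returning ball for $R^n$, and $\|(R^n)'\|$ is constant on $W$;
\item their union $\Omega_{i,n}$ satisfies $\rho\big((B_i\cap R^{-n}(B_i))\setminus\Omega_{i,n}\big)\le\e\rho(B_i)^2$.
\end{enumerate}
\end{Prop}

\begin{proof}
The measure $\rho$ vanishes on finite trees, so $J$ has at least two points. Let $v$ lie strictly between two of them, and let $U_1,U_2$ be the components of $\PB\setminus\{v\}$ containing them. Choose $N\ge1$ such that $R^N(U_1)$ and $R^N(U_2)$ contain $J$, and put $\kappa=1-d^{-N}$. Let $\Gamma_0$ be the convex hull of $o$, $v$, $R^{-1}(o)$ and, if $R$ is separable, the support of $\Ram$. Put $\Gamma=R(\Gamma_0)$, and let $\beta$ be its number of ends.

Let $B$ be a ball disjoint from $\Gamma$. A component of $R^{-1}(B)$ lies in a component $C$ of $\PB\setminus\Gamma_0$. By (F1), $R(C)$ is a ball with boundary in $\Gamma$, so it contains $B$. By (F4), $\|R'\|$ is constant on $C$. Using (F1) again, we conclude:
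\begin{enumerate}
\item[$(*)$] each component of $R^{-1}(B)$ is a ball disjoint from $\Gamma_0$, on which $\|R'\|$ is constant.
\end{enumerate}

Choose $l$ with $\beta\sum_{n>l}\kappa^{\lfloor n/N\rfloor}<\e$. Take a finite tree containing $\Gamma_*$ and $\Gamma,R(\Gamma),\dots,R^l(\Gamma)$. It contains $o$ and has measure zero. By inner regularity, finitely many components $B_1,\dots,B_k$ of its complement, each of positive measure, carry mass at least $1-\e$. Fix $B=B_i$.

Call a component $W$ of $R^{-n}(B)$ \emph{good} if $R^j(W)\cap\Gamma=\emptyset$ for $1\le j\le n$. Applying $(*)$ inductively, $W,R(W),\dots,R^{n-1}(W)$ are then balls disjoint from $\Gamma_0$, and $\|(R^n)'\|$ is constant on $W$. For $j\le n-N$, the ball $R^j(W)$ avoids $v$, so it misses $U_1$ or $U_2$. Its image under $R^N$ contains a point of $J$, and that point has a preimage in each of $U_1$ and $U_2$. So $R^N$ has degree at most $d^N-1$ on $R^j(W)$. By (F2),
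\begin{equation}\label{e:small}
\rho(W)\le\kappa^{\lfloor n/N\rfloor}\rho(B).
\end{equation}

Let $G_n$ be the union of the good components of $R^{-n}(B)$, and $Y_n$ the union of those that meet $\Gamma$. There are at most $\beta$ of the latter, since each contains an end of $\Gamma$, and there are none for $n\le l$. So \eqref{e:small} gives $\sum_n\rho(Y_n)<\e\rho(B)$. If $W$ is not good and $j\le n$ is the largest index with $R^j(W)\cap\Gamma\ne\emptyset$, then $R^j(W)\subseteq Y_{n-j}$. Hence
\[
\rho\big((B\cap R^{-n}(B))\setminus G_n\big)\le\sum_{m<n}\rho\big(B\cap R^{-(n-m)}(Y_m)\big).
\]
By mixing and dominated convergence, the right side tends to $\rho(B)\sum_m\rho(Y_m)$, which is less than $\e\rho(B)^2$.

Let $\cW_{i,n}$ consist of the good components that meet $B$. Such a $W$ and $B$ both omit $o$, so they are nested. For $n\ge N$, \eqref{e:small} forces $W\subsetneq B$, whence $\overline W\subset B=R^n(W)$.
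\end{proof}

\subsection{Proof of Theorem~\ref{t:C}}\label{ss:C}
Write $\sigma_n$ for the measure in the statement. By (F3) and (F5), we may assume that $\rho$ charges no segment of $\HK$. Let $\varphi\colon\PB\to[-1,1]$ be continuous, and let $\e>0$. Cover $\PB$ by finitely many open sets with finite boundary, on each of which $\varphi$ oscillates by at most $\e$. Apply Proposition~\ref{p:return} to a finite tree $\Gamma_*$ containing their boundaries. Then $\varphi$ oscillates by at most $\e$ on each $B_i$.

By Lemma~\ref{l:in} and (F2),
\[
\sigma_n(\Omega_{i,n})=d^{-n}\sum_{W\in\cW_{i,n}}\deg_{R^n}(W)=\frac{\rho(\Omega_{i,n})}{\rho(B_i)} .
\]
By mixing and Proposition~\ref{p:return}(2), this is within $2\e\rho(B_i)$ of $\rho(B_i)$ for large $n$. The degrees of all the balls in $\bigcup_i\cW_{i,n}$ therefore add up to at least $(1-3\e)d^n$. Lemma~\ref{l:out} gives
\begin{equation}\label{e:rest}
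\sigma_n\Big(\PB\setminus\bigcup_i\Omega_{i,n}\Big)\le6\e .
\end{equation}
Pick $b_i\in B_i$. For large $n$, both $\int\varphi\dd\sigma_n$ and $\int\varphi\dd\rho$ are within $O(\e)$ of $\sum_i\rho(B_i)\varphi(b_i)$, with an absolute implied constant. \qed

\section{Lyapunov exponent and classical repelling points}\label{s:4}

This section proves Theorem~\ref{t:D}. The ingredient still missing is the following statement, whose proof is given in \S\ref{ss:clt}.

\begin{Prop}\label{p:clt}
Suppose $\chi(R)=0$ and $\#\Rep(R)\ge3$. Then, under $\rho$, the functions $n^{-1/2}\log\|(R^n)'\|$ converge in law to a centered Gaussian of positive variance.
\end{Prop}

\subsection{Proof of Theorem~\ref{t:D}, assuming Proposition~\ref{p:clt}}
Put $\theta=\theta(R)$. If $\Rep(R)=\emptyset$, then $\chi(R)\le\chi_{\max}(R)\le0$ by Theorem~\ref{t:A}, so $\theta=0$ and there is nothing to prove. The theorem is also trivial if $\chi(R)=0$ and $\#\Rep(R)\le2$. In the remaining cases $R$ is separable, $\phi\in L^1(\rho)$ by \cite[Corollaire~3.2]{FRL}, and $\rho$ charges no segment by (F5).

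Put $A_n=\{\|(R^n)'\|>1\}$. We have
\begin{equation}\label{e:An}
\rho(A_n)\to\theta\qquad\text{and}\qquad\rho\big(A_n\triangle R^{-1}(A_n)\big)\to0 .
\end{equation}
For $\chi(R)\ne0$ this follows from Birkhoff's theorem. For $\chi(R)=0$ it follows from Proposition~\ref{p:clt}. Indeed, on $A_n\triangle R^{-1}(A_n)$ we have $\big|\log\|(R^n)'\|\big|\le|\phi\circ R^n-\phi|$ almost everywhere, and the right side is bounded in $L^1(\rho)$.

The next lemma uses an averaging device of Eagleson \cite{Eag}.

\begin{Lem}\label{l:mix}
For every Borel set $B$, we have $\rho(A_n\cap B\cap R^{-n}(B))\to\theta\rho(B)^2$.
\end{Lem}

\begin{proof}
Let $H_n$ be the indicator function of $B\cap R^{-n}(B)$, and put $H_{n,k}=\frac1k\sum_{j<k}H_n\circ R^j$. For fixed $k$, invariance and \eqref{e:An} give $\int_{A_n}(H_n-H_{n,k})\dd\rho\to0$. By mixing,
\[
\int H_n\dd\rho\to\rho(B)^2,\qquad\int H_n\cdot H_n\circ R^j\dd\rho\to\rho(B\cap R^{-j}(B))^2 .
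\]
Therefore
\[
\lim_{n\to\infty}\|H_{n,k}-\rho(B)^2\|_{L^2(\rho)}^2=\frac1{k^2}\sum_{i,j<k}\rho\big(B\cap R^{-|i-j|}(B)\big)^2-\rho(B)^4 .
\]
By mixing again, this tends to $0$ as $k\to\infty$. The lemma follows.
\end{proof}

Take $\varphi$, $\e$, $B_i$ and $\cW_{i,n}$ as in \S\ref{ss:C}. Since $\|(R^n)'\|$ is constant on $W\in\cW_{i,n}$, either $W\subseteq A_n$ or $W\cap A_n=\emptyset$. In the first case all classical fixed points of $R^n$ in $W$ are repelling, hence simple, and there are $\deg_{R^n}(W)$ of them by Lemma~\ref{l:in}. In the second case none is repelling. Thus
\[
d^{-n}\#\big(\RFix(R^n)\cap\PK\cap\Omega_{i,n}\big)=\frac{\rho(A_n\cap\Omega_{i,n})}{\rho(B_i)} .
\]
By Lemma~\ref{l:mix} and Proposition~\ref{p:return}(2), this is within $2\e\rho(B_i)$ of $\theta\rho(B_i)$ for large $n$. The repelling points outside the sets $\Omega_{i,n}$ are controlled by \eqref{e:rest}, and we conclude as in \S\ref{ss:C}. \qed

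\subsection{The central limit theorem}\label{ss:clt}
We use Gordin's martingale method \cite{Gor}. A central limit theorem for $\rho$ already appears in \cite{FRL10}; here we must handle the poles of $\phi$ and decide when the variance vanishes. We begin with a consequence of the H\"older continuity of the potential of $\rho$.

\begin{Lem}\label{l:L2}
The number $M=\sup_{y\in\PB}\|\la\cdot,y\ra\|_{L^2(\rho)}$ is finite.
\end{Lem}

\begin{proof}
Put $g=V_{R^*\delta_o/d}$. Up to a constant, $V_\rho=\sum_{j\ge0}d^{-j}g\circ R^j$. The function $g$ is bounded, and constant on each ball $B(z,1/L)$. By Lemma~\ref{l:local}(1), the first $n$ terms of the series are constant on $B(z,L^{-n})$. So $V_\rho$ oscillates by $O(d^{-n})$ there, uniformly in $z$. On the other hand,
\[
V_\rho(\zeta(z,L^{-n-1}))-V_\rho(\zeta(z,L^{-n-2}))\ge\rho(B(z,L^{-n-2}))\log L .
\]
Hence $\rho(B(z,L^{-n}))=O(d^{-n})$. It follows that $\rho\{\la\cdot,y\ra>t\}$ decays exponentially in $t$, uniformly in $y$.
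\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:clt}]
Since $R^*\rho=d\rho$, the operator $\Lambda=d^{-1}R_*$ is the adjoint of composition with $R$ in $L^2(\rho)$. Let $\nu=\Delta\phi$, a finitely supported measure by (F4). The Laplacian commutes with $R_*$, so $\Lambda^n\phi$ differs by a constant from the potential of $d^{-n}R^n_*\nu$. Its mean is $\chi(R)=0$. Lemma~\ref{l:L2} then gives $\|\Lambda^n\phi\|_{L^2(\rho)}\le2M|\nu|d^{-n}$, where $|\nu|$ is the total variation.

Thus $h=\sum_{n\ge1}\Lambda^n\phi$ converges in $L^2(\rho)$. Almost everywhere,
\begin{equation}\label{e:h}
h=c-\int\la\cdot,y\ra\dd\mu(y),\qquad\text{where }\mu=\sum_{n\ge1}d^{-n}R^n_*\nu
\end{equation}
and $c$ is a constant. By (F4), the restriction of $\mu$ to $\PK$ is positive, of mass $(2d-2)/(d-1)=2$.

The function $\psi=\phi+h-h\circ R$ satisfies $\Lambda\psi=0$. So $(\psi\circ R^n)_n$ is a stationary ergodic sequence of reversed martingale differences. By \cite{Gor}, $n^{-1/2}\sum_{j<n}\phi\circ R^j$ converges in law to a centered Gaussian of variance $\int\psi^2\dd\rho$.

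Suppose the variance is zero, so that $\phi=h\circ R-h$ almost everywhere. We show that $\mu(\{z\})=1$ for every $z\in\Rep(R)$. This gives $\#\Rep(R)\le2$, contrary to the hypothesis.

Let $z$ have period $q$ and multiplier $\lambda$, and put $B_k=B(z,r|\lambda|^{-k})$ with $r$ small. By Lemma~\ref{l:local}(3) applied to $R^q$, this map sends $B_{k+1}$ isomorphically onto $B_k$. On $B_1$ it has spherical derivative $|\lambda|$, and it decreases $\la\cdot,\cdot\ra$ by $\log|\lambda|$. Since $z\in J$, we can normalize $\rho|_{B_k}$ to a probability measure $\rho_k$, and $R^*\rho=d\rho$ gives $R^q_*\rho_{k+1}=\rho_k$. Integrating $h\circ R^q-h=\log|\lambda|$ against $\rho_{k+1}$ and summing, we get
\begin{equation}\label{e:avg}
\int h\dd\rho_k=\int h\dd\rho_0-k\log|\lambda| .
\end{equation}

Put $I_k(y)=\int\la x,y\ra\dd\rho_k(x)$. By Lemma~\ref{l:L2}, $0\le I_0\le M/\rho(B_0)$. If $y\in B_k$, then $I_k(y)=k\log|\lambda|+I_0(R^{qk}(y))$. If $y\notin B_k$, then $I_k(y)=\la z,y\ra\le k\log|\lambda|+\log(1/r)$. So $I_k/k$ is uniformly bounded for $k\ge1$. It tends to $\log|\lambda|$ at $z$ and to $0$ elsewhere. By \eqref{e:h} and dominated convergence,
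\[
\frac1k\int h\dd\rho_k\longrightarrow-\mu(\{z\})\log|\lambda| .
\]
Comparing with \eqref{e:avg} gives $\mu(\{z\})=1$.
\end{proof}

\section{Examples and conjectures}\label{s:5}

\subsection{Examples}
The first example shows that the exceptions in Corollary~\ref{c:B} occur. Levy \cite{Levy} pointed out that wild ramification can make multipliers degenerate, and that B\'ezivin's argument carries over to positive characteristic under a tameness hypothesis.

\begin{Ex}\label{ex:p}
Let $K$ have characteristic $p>0$, let $|a|>1$, and consider
\[
R_1(T)=aT(1+T)^p,\qquad R_2(T)=T\Big(\frac{T+a}{aT+1}\Big)^p .
\]
Both maps fix $0$ and $\infty$ and satisfy $R'=R/T$. Every other cycle therefore has multiplier $1$. It follows that $\Rep(R_1)=\{0\}$ and $\Rep(R_2)=\{0,\infty\}$. The classical Julia sets contain the infinite backward orbit of $0$, so density fails.

Moreover, by \cite[Corollaire~3.2]{FRL} and invariance,
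\[
\chi(R_1)=\int(\log|R_1|-\log|T|)\dd\rho_{R_1}=0 .
\]
Then $\rho_{R_1}(\PK)=1$ by \cite[Th\'eor\`eme~B(2)]{FRL}, and yet $\theta(R_1)=0$. So in positive characteristic the condition on $\Rep(R)$ in Theorem~\ref{t:D} cannot be replaced by $\rho_R(\PK)=1$.
\end{Ex}

\begin{Ex}\label{ex:half}
Let $K$ have characteristic zero and residue characteristic $p>0$. Consider Benedetto's family, as in \cite[Exemple~5.4]{FRL}:
\[
P(T)=(1-a)T^{p+1}+aT^p,\qquad1<|a|\le|p|^{1-p}.
\]
The finite critical points are $0$ and a point of absolute value $|p|$. Both lie in the invariant disk $\{|T|\le|a|^{-1/(p-1)}\}$, so Przytycki's formula \cite[Proposition~3.3]{FRL} gives $\chi(P)=\log|p+1|=0$. The fixed point $1$ has multiplier $p+1-a$ and is repelling. By Corollary~\ref{c:B}, $\Rep(P)$ is infinite. Hence asymptotically half of the $(p+1)^n$ solutions of $P^n(z)=z$ in $K$ are repelling.
\end{Ex}

\subsection{Conjectures}
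Favre and Rivera-Letelier state three conjectures in \cite[\S5.2]{FRL}. The first is Theorem~\ref{t:C}. The third says that repelling points in $\HK$ are negligible when $\chi(R)>0$, and was proved by Bottiglione \cite{Bot}. Theorems~\ref{t:C} and~\ref{t:D} show that, for every $R$, the weighted repelling points in $\HK$ converge to $(1-\theta(R))\rho_R$.

The second conjecture predicts a unique measure of maximal entropy, towards which the \emph{unweighted} repelling points equidistribute. We obtain only the following partial result, whose new case is $\theta(R)=1/2$.

\begin{Cor}
If $\theta(R)>0$, the uniform probability measures on $\RFix(R^n)$ converge to $\rho_R$, which is a measure of maximal entropy.
\end{Cor}

\begin{proof}
These measures are invariant. By Theorem~\ref{t:D}, they are at most $(\theta(R)^{-1}+o(1))\sigma_n$. By Theorem~\ref{t:C}, any cluster point is at most $\rho_R/\theta(R)$, so it equals $\rho_R$ by ergodicity. Finally, $\rho_R(\PK)=1$ by \cite[Th\'eor\`eme~B(2),(3)]{FRL}. The entropy of $\rho_R$ and the topological entropy are then both $\log d$ by \cite[Th\'eor\`emes~C and~D]{FRL10}.
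\end{proof}

We do not prove uniqueness of the measure of maximal entropy, and we leave the second conjecture open for wildly ramified maps with $\theta(R)=0$.

\end{document}
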